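# Linear bounds in the genus for torsion points on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus $g\ge2$ over a number field, with good reduction at an unramified prime above $p\ge5$. We prove that $X$ contains at most $2p^3(g-1)$ torsion points of its Jacobian. For curves not definable over $\overline{\mathbb Q}$ we prove the uniform bound $42(g-1)$. Both bounds have the optimal order of growth in $g$, and both extend to subgroups of small rank. The proofs use the quasi-linearity of $\delta$-characters, which Buium and Miller used to construct perfectoid spaces.

## 1. Introduction

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a field $F$ of characteristic $0$. Let $A$ be its Jacobian. Embed $X$ in $A$ by $x\mapsto x-\alpha$, where $\alpha$ is an $F$-rational divisor class of degree one. For a subgroup $\Gamma\subset A(\bar F)$ of finite rank $r=\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$, put
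$$X(\Gamma)=X(\bar F)\cap\Gamma .$$
Write $X_{\rm tors}$ for this set when $\Gamma$ is the full torsion subgroup.

Raynaud [R] proved that $X_{\rm tors}$ is finite, and Kühne [K] bounded its size in terms of $g$. We study **how fast this size can grow with $g$**. The Weierstrass points of a hyperelliptic curve give the lower bound $2g+2$.

### Previous results

* **Good reduction at an unramified prime above $p$.** For $p>2g$, Buium [B3], using Coleman [C3], proved
$$\#X_{\rm tors}\le p^{4g}3^g[p(2g-2)+6g]\,g!.$$
Poonen [P] lowered $4g$ to $3g$. Dogra and Pandit [DP1] treated groups of rank $r$ in the division hull of the unramified points. They bounded the reduction of $X(\Gamma)$ by $p^{3g+r}3^g[p(2g-2)+6g]g!$, and, when $r<g$, bounded $\#X(\Gamma)$ by this number plus $2r$. A linear bound, $pg$, was known when $A$ has complex multiplication and ordinary reduction (Coleman [C1]).

* **Arbitrary curves.** Yu, Yuan and Zhou [YYZ] proved
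$$\#X_{\rm tors}\le3.2\cdot10^{11}g^{17/3},\qquad \#X(\Gamma)\le10^{13}g^8\min\Big\{1+\tfrac5{4\sqrt g},\,1+\tfrac{3\log g}g\Big\}^r .$$

* **Non-isotrivial curves.** Looper, Silverman and Wilms [LSW] proved $\#X_{\rm tors}\le16g^2+32g+124$ over function fields. For curves not definable over $\overline{\mathbb Q}$, [YYZ] bounds $\#X(\Gamma)$ by $1.8\cdot10^6g^3(1+\frac5{4\sqrt g})^r$ and by $2.5\cdot10^4g^8(1+\frac{3\log g}g)^r$.

### New results

**Theorem A.** *Let $F$ be a number field. Suppose that $X$ has good reduction at a prime $\mathfrak p$ that is unramified over $p\ge5$. Suppose that every element of $\Gamma$ has a positive multiple in $A(F)$.*

1. *$\#X_{\rm tors}\le2p^3(g-1)$.*
2. *If $r<g$, then $\#X(\Gamma)\le(2p^4+3)(g-1)$.*
3. *For every $r$, the reduction of $X(\Gamma)$ at a prime of $\bar F$ above $\mathfrak p$ has at most $2p^{5+4r/g}(g-1)$ elements.*

**Theorem B.** *Let $F$ be any field of characteristic $0$, and suppose that $X_{\bar F}$ is not definable over $\overline{\mathbb Q}$. If $r\le g-2$, then*
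$$\#X(\Gamma)\le42(g-1).$$
*In particular $\#X_{\rm tors}\le42(g-1)$ for every Abel–Jacobi embedding.*

Theorem B covers all non-isotrivial curves over function fields of characteristic $0$.

Consider the curves $y^2=f(x)$, with $f$ monic of degree $2g+1$ and either generic, or integral and separable modulo $p$. Together with the theorems, they show that **the maximal number of torsion points has exact order $g$**, both for curves not definable over $\overline{\mathbb Q}$ and in Theorem A for each fixed $p$.

Theorem A(1) always improves the Buium–Poonen bound. It improves [YYZ] whenever $p\le5000\,g^{14/9}$. Part (2) bounds $\#X(F)$ when $\operatorname{rank}A(F)<g$. Unlike Coleman's bound [C2], it does not depend on the residue degree of $\mathfrak p$. We do not prove a linear bound independent of $p$ for curves over $\overline{\mathbb Q}$.

### Method

Buium and Miller [BM, §§6–7] attach perfectoid spaces to the kernels of $\delta$-characters of elliptic curves. Their key step is that such a character is *quasi-linear*. In particular, if $\Omega\,dt$ is the invariant differential, the second order character satisfies
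$$\psi\equiv\Omega^{p^2}(t')^p+\lambda\,\Omega^p\,t'+c(t)\pmod p,$$
so modulo $p$ it cuts out a cover of degree $p$.

We apply this idea to a Jacobian. A dimension count gives at least $g$ equations of this shape that vanish on the unramified torsion points. Quasi-linearity and Clifford's theorem show that two equations of low degree are coprime on $X$. Their resultant is a pluricanonical form whose weight is independent of $g$. Theorem B runs the same elimination with Manin's differential characters [Ma], where common factors can occur and need a separate estimate.

We use Clifford's theorem in the following form: if $h^0(E)>0$ and $h^0(K_X-E)>0$, then $h^0(E)\le1+\frac12\deg E$.

## 2. Quasi-linear characters modulo $p$

In §§2–4, $p\ge5$, $k=\overline{\mathbb F}_p$, $W=W(k)$ and $K=W[1/p]$. The curve $X$ is smooth and proper over $W$, and is embedded in its Jacobian $A$ over $W$. Fix a basis $\omega_1,\dots,\omega_g$ of $H^0(A,\Omega^1)=H^0(X,\Omega^1)$. The kernel of $A(W)\to A(k)$ is torsion free.

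We recall the following from [B2, B3]. For $Y$ smooth over $W$, let $Y^1$ be the reduction modulo $p$ of the first arithmetic jet space $J^1Y$.

* The functor $Y\mapsto Y^1$ commutes with products. There is a functorial map $\nabla:Y(W)\to Y^1(k)$ lifting reduction.
* The map $Y^1\to Y_k$ is, functorially, a torsor under the Frobenius pullback of the tangent bundle.
* If $U\subset X$ is affine with an étale coordinate $t$, then $\mathcal O(J^1U)$ is the $p$-adic completion of $\mathcal O(U)[t']$. There is a Frobenius lift $\phi:\mathcal O(U)\to\mathcal O(J^1U)$ with $\phi(t)=t^p+pt'$. For a second coordinate $u$, on $U^1$ we have
$$u'=(du/dt)^p\,t'+\beta,\qquad \beta\in\mathcal O(U_k).\tag{2.1}$$

Thus $G=A^1$ is a smooth commutative algebraic group, and there is an extension
$$0\to V\to G\to A_k\to0,\qquad V\cong\mathbb G_a^g .$$
The coordinates $z_j$ on $V$ correspond to the $\omega_j$. The torsor action on $G$ is translation by $V$.

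A *character* is a homomorphism $\psi:G\to\mathbb G_a$. Since $\operatorname{Hom}(A_k,\mathbb G_a)=0$, it is determined by its restriction to $V$, which is an additive polynomial $\sum_{i,j}\lambda_{ij}z_j^{p^i}$. We say that $\psi$ has *level $\le m$* if only indices $i\le m$ occur.

Fix a subgroup $\Gamma\subset A(W)$ of rank at most $r$. Let $N_m$ be the $k$-vector space of characters of level $\le m$ vanishing on $\nabla\Gamma$. Put $N_{-1}=0$.

**Lemma 2.1.** $\dim N_m\ge gm-r$.

*Proof.* The additive polynomials of level $\le m$ form a space of dimension $g(m+1)$. Such a polynomial extends to $G$ exactly when it is killed by the $k$-linear pushout map
$$\operatorname{Hom}(V,\mathbb G_a)\to\operatorname{Ext}(A_k,\mathbb G_a).$$
For any abelian variety $B$, we have $\dim\operatorname{Ext}(B,\mathbb G_a)=\dim B$ [S, Ch. VII].

Let $T=A(W)[p]\cong(\mathbb Z/p)^s$. It injects into $A(k)$, so $G$ is the pullback of the extension $G/\nabla T$ of $A_k/T$ by $V$. The pushout map therefore factors through the last arrow of the exact sequence
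$$0\to\operatorname{Hom}(T,\mathbb G_a)\to\operatorname{Ext}(A_k/T,\mathbb G_a)\to\operatorname{Ext}(A_k,\mathbb G_a).$$
So its rank is at most $g-s$.

Vanishing on $\nabla\Gamma$ imposes at most $\dim_{\mathbb F_p}\Gamma/p\Gamma$ further linear conditions. The torsion subgroup of $\Gamma$ contributes at most $s$ to this dimension, and the torsion-free quotient at most $r$. Hence
$$\dim N_m\ge g(m+1)-(g-s)-(r+s).\qquad\square$$

**Lemma 2.2 (quasi-linearity).** *The restriction to $U^1$ of a character of level $\le m$ is*
$$\psi=c+\sum_{i=0}^m(b_i^p\,t')^{p^i},\qquad c,b_i\in\mathcal O(U_k).\tag{2.2}$$
*Here $b_i=0$ if and only if $\lambda_{ij}=0$ for all $j$.*

*Proof.* Write $\omega_j=a_j\,dt$. By functoriality of the torsor structure, the images in $G$ of $(x,t')$ and $(x,0)$ differ by $(a_j(x)^pt')_j\in V$. Take $c(x)=\psi(x,0)$ and $b_i=\sum_j\lambda_{ij}^{1/p^{i+1}}a_j$. The last assertion holds because the $a_j$ are linearly independent over $k$. $\square$

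**Lemma 2.3.** *The formula*
$$\omega(\psi)=dc-b_0^p\,t^{p-1}dt$$
*defines a $k$-linear map from characters to $H^0(X_k,\Omega^1)$. If $\psi\in N_m$ and $\omega(\psi)=0$, then $\psi=\chi^p$ for some $\chi\in N_{m-1}$.*

*Proof.* Let $\theta_t=t^{p-1}dt+dt'$, the reduction of $p^{-1}d\phi(t)$. The identity $d\phi(u)=\phi(du/dt)\,d\phi(t)$ gives $\theta_u=(du/dt)^p\theta_t$. So the decomposition
$$\Omega^1_{U^1}=\mathcal O\,dt\oplus\mathcal O\,\theta_t$$
does not depend on $t$. (A corresponding splitting of tangent spaces appears in [DP2].) By (2.2), $d\psi=\omega(\psi)+b_0^p\theta_t$. Hence the local forms $\omega(\psi)$ glue. Linearity is clear.

Suppose $\omega(\psi)=0$. The Cartier operator kills $dc$ and sends $b_0^pt^{p-1}dt$ to $b_0\,dt$. So $b_0=0$ and $dc=0$.

The invariant form $d\psi$ on $G$ therefore restricts to zero on $V$, and so comes from an invariant form on $A_k$. That form vanishes on $X_k$ because $dc=0$, so it is zero. As $G$ is smooth, $\psi=\chi^p$ for a regular function $\chi$. This function is additive because $G\times G$ is reduced, and it lies in $N_{m-1}$. $\square$

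Put $e_m=\dim\omega(N_m)$. Lemma 2.3 gives $e_m\ge\dim N_m-\dim N_{m-1}$. With Lemma 2.1, we obtain
$$e_0\le e_1\le\cdots,\qquad e_0+\dots+e_m\ge gm-r.\tag{2.3}$$

**Lemma 2.4.** *If $e_m>1+(g-1)/p$, the elements of $N_m$ have no nonconstant common factor in $k(X)[t']$.*

*Proof.* Suppose they have a common root $\rho$ in an algebraic closure of $k(X)$. Let $n\ge0$ be minimal such that $\xi=\rho^{p^n}$ is separable over $k(X)$. Put $L=k(X)(\xi)$, so that $[L(\rho):L]=p^n$.

Take $\psi\in N_m$ as in (2.2), with $b_i=0$ for $i>m$. The elements $1$ and $\rho^{p^i}$, for $0\le i<n$, are linearly independent over $L$. So $b_i=0$ for $i<n$, and
$$c+\sum_{i\ge n}b_i^{p^{i+1}}\xi^{p^{i-n}}=0 .$$
Differentiating in $\Omega^1_{L/k}=L\,dt$ gives $dc=-b_n^{p^{n+1}}d\xi$. Thus
$$\omega(\psi)=-b_n^{p^{n+1}}\eta,\qquad
\eta=\begin{cases}d\xi&\text{if }n>0,\\ d\xi+t^{p-1}dt&\text{if }n=0.\end{cases}$$

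The form $\eta$ does not depend on $\psi$. So if we fix a nonzero $\nu\in\omega(N_m)$, every element of $\omega(N_m)$ equals $f^p\nu$ for some $f\in k(X)$. Regularity means that $f\in H^0(X_k,\mathcal O(E))$, where $E=\lfloor\operatorname{div}(\nu)/p\rfloor$. Since $0\le E\le\operatorname{div}\nu$, Clifford's theorem gives
$$e_m\le h^0(E)\le1+(g-1)/p,$$
a contradiction. $\square$

**Proposition 2.5.** *If $N_l\ne0$ and $e_m>1+(g-1)/p$, then the reduction of $X(W)\cap\Gamma$ has at most $2p^{l+m+1}(g-1)$ elements.*

*Proof.* Choose a nonzero $\psi_1\in N_l$. For each irreducible factor of $\psi_1$ in $k(X)[t']$, the elements of $N_m$ divisible by it form a proper subspace, by Lemma 2.4. Since $k$ is infinite, some $\psi_2\in N_m$ is coprime to $\psi_1$.

By Lemma 2.2, their degrees in $t'$ satisfy $1\le d_1\le p^l$ and $1\le d_2\le p^m$. By (2.1), the expressions
$$\operatorname{Res}_{t'}(\psi_1,\psi_2)\,(dt)^{pd_1d_2}$$
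glue to a nonzero global section of $(\Omega^1_{X_k})^{\otimes pd_1d_2}$.

If $x\in X(W)\cap\Gamma$, both $\psi_i$ vanish at $\nabla x$, so this section vanishes at the reduction of $x$. It has at most $pd_1d_2(2g-2)$ zeros. $\square$

## 3. Division points are unramified

For $p>2g$, the next statement is due to Coleman [C3] and Dogra–Pandit [DP1]. For $p\ge5$ it follows from Minamide's recent proof of Coleman's conjecture [Mi]. We include a short proof to keep the paper self-contained. The reduction to exponent $p$ is an idea of Hoshi [H], and the Galois argument in Step 1 is as in [BR].

**Proposition 3.1.** *If $x\in X(\bar K)$ has a positive multiple in $A(K)$, then $x\in X(W)$.*

*Proof.* Normalize $v(p)=1$. The valuation of a vector means the minimum over its coordinates.

Choose $x_0\in X(W)$ with the same reduction as $x$, a parameter $t$ at $x_0$, and coordinates $Y$ on the formal group $\hat A$. Write a basis of invariant forms as $B(Y)\,dY$, with $B\in GL_g(W[[Y]])$ and $B(0)=1$. Then
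$$B([p]Y)\,d([p]Y)=p\,B(Y)\,dY.\tag{3.1}$$

The map $z\mapsto z-x_0$ is given by some $\gamma(t)\in tW[[t]]^g$. Put $\tau=t(x)$ and $P=\gamma(\tau)$. Integers prime to $p$ act invertibly on $\hat A$, so $c=[p^n]P$ lies in $pW^g$ for some $n$. Take $n$ minimal, and suppose for contradiction that $n\ge1$.

The point $y=[p^{n-1}]P$ is not $K$-rational, but $[p]y$ is. The subgroup $\{v>1/(p-1)\}$ is Galois stable, and the logarithm shows that it is torsion free. So it cannot contain $y$. Hence
$$0<v(\tau)\le v(y)\le1/(p-1).\tag{3.2}$$

*Step 1: $n\ge2$ is impossible.* Put $q=p^{n-1}$ and $L=K(A[q],[p]P)$. This field is generated by the points of $\coprod_{0\le i<q}[q]^{-1}([i]c)$, the Kummer extension of $\mathbb Z/q$ by $A[q]$. That is a finite flat commutative group scheme over $W$ killed by $p^{n-1}$. For any such field, Fontaine's theorem [F] bounds the valuation $\mathfrak d$ of the different of $L/K$:
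$$\mathfrak d<n-1+1/(p-1).\tag{3.3}$$

If $\sigma$ fixes $L$, then $\sigma P-P\in A[p]$ is fixed by $\sigma$. So $\sigma x+\sigma^{-1}x\sim2x$. If $\sigma x\ne x$, then $2x$ and $2\sigma x$ both belong to the unique hyperelliptic pencil. Then $\sigma P-P$ is killed by both $2$ and $p$, a contradiction. Hence $P$ and $y$ are defined over $L$.

Write $\mathcal O_L=W[[u]]/(E)$, with $u\mapsto\pi$ and $E=u^e+p\,\epsilon(u)$ Eisenstein. Then $\mathfrak d=v(E'(\pi))$. Put $a=e\,v(y)<e$. Lift $y$ to a series $y(u)=y_au^a+\cdots$ over $W$, with $y_a\not\equiv0\pmod p$. We can write
$$[p]y(u)-c=E(u)Q(u),$$
subtracting coordinatewise. Modulo $u^{a+1}$ this gives $\epsilon Q\equiv y_au^a-c/p$. So $v(Q(\pi))\le a/e\le1/(p-1)$. Differentiating at $\pi$ and using (3.1),
$$1+v(y'(\pi))=\mathfrak d+v(Q(\pi))\le\mathfrak d+1/(p-1).$$

On the other hand, $y(u)\equiv[p^{n-1}]P(u)\pmod E$ for a lift $P(u)$ of $P$. By (3.1), $v(y'(\pi))\ge\min(n-1,\mathfrak d)$. These two inequalities give $\mathfrak d\ge n-1/(p-1)$, contradicting (3.3).

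*Step 2: $n=1$ is impossible.* Put $R(t)=[p]\gamma(t)$. By (3.1), $R'\equiv0\pmod p$. Therefore $R\equiv0\pmod{(p,t^p)}$, and
$$R'/p\equiv B(\gamma)\gamma'\pmod{(p,t^p)}.$$
The entries of $B(\gamma)\gamma'\,dt$ are the expansions of a basis of the differentials on $X$.

Let $f=\sum f_it^i$ range over the $W$-linear combinations of the coordinates of $R(t)-c$. Then $f(\tau)=0$, and $p\mid f_i$ unless $i$ is a positive multiple of $p$.

The polynomials $\sum_{i\le3}(f_i/p)t^i\bmod p$ span a space of dimension at least $2$. Indeed, their derivatives are the expansions modulo $t^3$ of the differentials on $X_k$. These span a space of dimension $4-h^0(3\bar x)\ge2$, where $\bar x$ is the reduction of $x$. So at least two different values $j\in\{0,1,2,3\}$ occur as the least index with $v(f_j)=1$.

Take such an $f$, and put $\lambda=v(\tau)\le1/4$. Among the terms $f_i\tau^i$ with $p\mid f_i$, the $j$-th has strictly least valuation, namely $1+j\lambda<2$. The terms with unit coefficient have distinct valuations $i\lambda$.

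Since $f(\tau)=0$, there is a first unit coefficient $f_N$, and $N\lambda=1+j\lambda$. As $p\mid N$, the number $1/\lambda$ is an integer congruent to $-j$ modulo $p$. This cannot hold for two different $j\le3$. $\square$

## 4. Proof of Theorem A

The chosen prime gives embeddings $F\subset K$ and $\bar F\subset\bar K$. Since $A(K)=A(W)$, the embedding $X\to A$ extends over $W$. By Proposition 3.1, $X(\Gamma)\subset X(W)$. So we may replace $\Gamma$ by $\Gamma\cap A(W)$ and apply Proposition 2.5.

**Part (3).** Take
$$l=1+\lfloor r/g\rfloor,\qquad m=\Big\lfloor\frac p{p-1}\cdot\frac{g+r}{g-1}\Big\rfloor .$$
Lemma 2.1 gives $N_l\ne0$. By (2.3),
$$e_m\ge g-\frac{g+r}{m+1}>1+\frac{g-1}p .$$
Finally $m\le\frac52(1+r/g)$, so $l+m+1\le5+4r/g$.

**Parts (1) and (2).** When $r<g$ we have $N_1\ne0$. The inequalities (2.3) allow the following choices.

| Case | $(l,m)$ | Lower bound for $e_m$ |
|---|---|---|
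| $r=0,\ N_0=0$ | $(1,1)$ | $g$ |
| $r=0,\ N_0\ne0$ | $(0,2)$ | $2g/3$ |
| $r<g,\ N_0=0$ | $(1,2)$ | $(g+1)/2$ |
| $r<g,\ N_0\ne0$ | $(0,3)$ | $(2g+1)/4$ |

Each lower bound exceeds $1+(g-1)/5$ for $g\ge2$. So the reduction of $X(\Gamma)$ has at most $2p^3(g-1)$ points if $r=0$, and at most $2p^4(g-1)$ points if $r<g$. Reduction is injective on the torsion of $A(W)$, which proves (1).

For (2) we count within residue classes by the Chabauty–Coleman argument [C2]. The logarithms of $\Gamma$ span a $K$-subspace of dimension at most $r<g$. So there is a differential $\omega$ on $X$ over $W$, nonzero modulo $p$, with $\int_x^y\omega=0$ for all $x,y\in X(\Gamma)$.

Let $t=pu$ be a parameter at $x\in X(\Gamma)$, and let $n$ be the order of $\omega\bmod p$ at $\bar x$. On the residue class of $x$, the integral is
$$\sum_{i\ge1}\alpha_i\,\frac{p^i}i\,u^i,\qquad \alpha_i\in W,\quad\alpha_{n+1}\in W^\times .$$
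The $i$-th coefficient has valuation at least $1+\frac34(i-1)$. The $(n+1)$-st has valuation at most $n+1$. By Strassmann's theorem there are at most $1+\frac43n$ zeros $u\in W$. Summing over residue classes,
$$\#X(\Gamma)\le2p^4(g-1)+\tfrac43(2g-2)\le(2p^4+3)(g-1).\qquad\square$$

## 5. Proof of Theorem B

We may assume that $F$ is algebraically closed. Some local function $f$ on the coarse moduli space $M_{g,\mathbb Q}$ has a transcendental value at $X$. Choose a derivation $\partial$ of $F$ with $\partial f(X)\ne0$.

### 5.1. Differential characters

We use the jet spaces of [B1]. For an $F$-algebra $R$, they are given by $J^nY(R)=Y(R[z]/z^{n+1})$, where $F$ acts through $a\mapsto\sum(\partial^ia)z^i/i!$.

If $U\subset X$ is affine with étale coordinate $t$, then
$$\mathcal O(J^nU)=\mathcal O(U)[t',\dots,t^{(n)}].$$
Give $t^{(i)}$ weight $i$. There is a total derivation $D$ extending $\partial$, with $Dt^{(i)}=t^{(i+1)}$. There are functorial maps $\nabla:Y(F)\to J^nY(F)$ with $(Dh)(\nabla y)=\partial(h(\nabla y))$.

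The space $J^1X$ is a torsor under the tangent bundle of $X$, and **it has no section**. A section would lift $\partial$ to $\mathcal O_X$. It would thus identify the base changes of $X$ to $F[z]/z^2$ along $a\mapsto a$ and $a\mapsto a+z\,\partial a$, forcing $\partial f(X)=0$.

In this section, $N_n$ denotes the space of homomorphisms $J^nA\to\mathbb G_a$ vanishing on $\nabla\Gamma$. Then $N_0=0$ and $N_n\subset N_{n+1}$. By functoriality of $D$, also $DN_n\subset N_{n+1}$.

**Lemma 5.1.** *We have $\dim N_n\ge gn-g-r$. For $n\ge1$, each $\psi\in N_n$ restricts on $J^nU$ to*
$$\psi=D^{n-1}(a\,t')+(\text{terms of weight}\le n-1),\tag{5.1}$$
*where $a\,dt\in H^0(X,\Omega^1)$. This form, the symbol of $\psi$, vanishes exactly when $\psi\in N_{n-1}$.*

*Proof.* Let $\omega_j=a_j\,dt$ be a basis of differentials. Their formal logarithms identify $V_n=\ker(J^nA\to A)$ with the vector group $(zF[z]/z^{n+1})^g$. Let $w_{ij}$ be the coefficient of $z^i/i!$ in the $j$-th logarithm.

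The linear forms on $V_n$ make up a space of dimension $gn$. Extending to $J^nA$ imposes at most $\dim\operatorname{Ext}(A,\mathbb G_a)=g$ conditions. Since $F$ is torsion free, vanishing on $\nabla\Gamma$ imposes at most $r$ more.

Let $\xi$ be a jet of $U$. Let $\xi_0$ be the jet over the same point with $t'=\dots=t^{(n)}=0$. Then $\psi(\xi_0)$ has weight $0$, and the $j$-th logarithm of $\xi-\xi_0$ is
$$\int_{\xi_0}^{\xi}\omega_j=\sum_{q\ge1}\frac1{q!}\,\frac{d^{q-1}a_j}{dt^{q-1}}(\xi_0)\Big(\sum_{i\ge1}t^{(i)}\frac{z^i}{i!}\Big)^q .$$
So $w_{ij}(\xi-\xi_0)$ has weight at most $i$. By the chain rule, its part of weight $i$ is that of $D^{i-1}(a_jt')$.

If $\psi|_{V_n}=\sum\lambda_{ij}w_{ij}$, this proves (5.1) with symbol $\sum_j\lambda_{nj}\omega_j$. The symbol vanishes exactly when $\psi$ factors through $J^{n-1}A$. $\square$

Let $S_n\subset H^0(X,\Omega^1)$ be the space of symbols of $N_n$, and let $u_n$ be its codimension. Since $D\psi$ has the same symbol as $\psi$, we have $S_n\subset S_{n+1}$. Hence
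$$n\,u_n\le u_1+\dots+u_n\le g+r\le2g-2.\tag{5.2}$$

If $S_n\ne0$, let $B_n$ be its base divisor. Clifford's theorem for $K_X-B_n$ gives
$$\deg B_n\le2u_n\le4(g-1)/n.\tag{5.3}$$

### 5.2. Characters along a first order equation

By a *horizontal curve* we mean the smooth projective model $C$ of an irreducible curve in $J^1X$ dominating $X$. The field $F(C)$ has a unique derivation $D$ extending $\partial$ with $Dt=t'$. Substituting $D^it$ for $t^{(i)}$ turns $\psi\in N_n$ into a rational function $\psi_C$ on $C$. These constructions do not depend on $t$, and $(D\psi)_C=D(\psi_C)$.

**Lemma 5.2.** *Let $x\in X(\Gamma)$. If $y\in C$ maps to $\nabla x\in J^1X$ and is unramified over $X$, then $\psi_C(y)=0$ for all $n$ and all $\psi\in N_n$.*

*Proof.* Since $t-t(x)$ is a uniformizer at $y$ and $t'$ is regular there, $D$ preserves $\mathcal O_{C,y}$. The map $h\mapsto(Dh)(y)-\partial(h(y))$ is an $F$-linear derivation that kills $t$, so it is zero. Hence $(D^it)(y)=\partial^i(t(x))$ for all $i$, and $\psi_C(y)=\psi(\nabla x)=0$. $\square$

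Next we bound poles. Let $y\in C$ lie over any $x\in X$. Choose $t$ vanishing at $x$, and put $e=\operatorname{ord}_yt$. Let $s$ be a uniformizer at $y$. On $F((s))$ we have $D=\partial+(Ds)\,d/ds$, with $\partial$ acting on coefficients. Put
$$\mu=\max(0,\,1-\operatorname{ord}_yDs).$$
Then
$$\operatorname{ord}_yDh\ge\operatorname{ord}_yh-\mu,\quad\text{with equality if }\mu>0\text{ and }\operatorname{ord}_yh\ne0.\tag{5.4}$$

In particular $\operatorname{ord}_yD^it\ge e-i\mu$. If $\mu\le1$, then $D$ preserves $\mathcal O_{C,y}$. It follows that, for $\psi\in N_n$,
$$\text{a pole of }\psi_C\text{ at }y\text{ requires }\mu\ge2\text{ and has order at most }n\mu-e.\tag{5.5}$$

**Lemma 5.3.** *Let $C$ be a horizontal curve of degree $d$ over $X$. Suppose that $S_m\ne0$ and that $\psi_C=0$ for all $\psi\in N_m$. Then some $\chi\in\bigcup_nN_n$ has $\chi_C\ne0$ and*
$$\deg\chi_C\le4d\,(2+1/m)(g-1).$$

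*Proof.* Let $n\ge m$ be such that $\psi_C=0$ for all $\psi\in N_n$. In the notation above, let $b$ be the multiplicity of $x$ in $B_n$. Choose $\psi\in N_n$ whose symbol $a\,dt$ has order $b$ at $x$.

*Claim 1: if $b=0$, every $D^it$ is regular at $y$.* Otherwise let $D^jt$ be the first with a pole. By (5.4), there is $\kappa\ge e>0$ such that
$$\operatorname{ord}_yD^it=\kappa-i\mu<0\quad\text{for all }i\ge j.$$
Take $l\ge\max(j,n)$. In $(D^{l-n}\psi)_C$, the term $a\,t^{(l)}$ has order $\kappa-l\mu<0$.

Consider any other monomial. Suppose it has $q$ factors $t^{(i)}$ with $i\ge j$, of total weight $w\le l$. Then $(q,w)\ne(1,l)$, so its order is at least $q\kappa-w\mu>\kappa-l\mu$. This contradicts $(D^{l-n}\psi)_C=0$.

*Claim 2: $\mu\le e(b+1)$.* Otherwise (5.4) gives
$$\operatorname{ord}_yD^{n-1}(a\,t')=e(b+1)-n\mu<-(n-1)\mu .$$
The remaining terms of (5.1) have order at least $-(n-1)\mu$. This contradicts $\psi_C=0$.

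If $B_n=0$, Claim 1 shows that $C\to J^1X$ is defined everywhere. Taking $1/d$ times the trace then gives a section of $J^1X\to X$, which is impossible. So $B_n\ne0$, and (5.3) bounds $n$.

Take $n$ maximal, and choose $\chi\in N_{n+1}$ with $\chi_C\ne0$. By Claim 1, its poles lie over $B_n$. By (5.5) and Claim 2, each has order at most
$$e\big((n+1)(b+1)-1\big)\le(2n+1)\,eb .$$
Thus $\deg\chi_C\le(2n+1)\,d\deg B_n$, and (5.3) finishes the proof. $\square$

### 5.3. The count

**Case 1: $S_1\ne0$.** Choose a nonzero $\psi=at'+c\in N_1$, and discard the at most $2g-2$ zeros of its symbol. For the remaining $x\in X(\Gamma)$, the point $\nabla x$ lies on the horizontal curve $C$ given by $t'=-c/a$. This curve has degree $1$ over $X$.

If some $\chi\in N_1$ has $\chi_C\ne0$, then $\deg\chi_C\le2g-2$. Otherwise Lemma 5.3 gives a nonzero $\chi_C$ of degree at most $12(g-1)$. By Lemma 5.2, $\#X(\Gamma)\le14(g-1)$.

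**Case 2: $S_1=0$.** Now $u_1=g$, so (5.2) gives $\dim S_2\ge2$. Choose $\psi_1,\psi_2\in N_2$ with linearly independent symbols $a_i\,dt$. By (5.1),
$$\psi_i=a_i\,t''+\frac{da_i}{dt}(t')^2+b_i\,t'+c_i .$$
Eliminate $t''$:
$$Q=a_1\psi_2-a_2\psi_1=q_2(t')^2+q_1t'+q_0 .$$
The expressions $Q\,dt$ glue to a section of the pullback of $\Omega^1_X$ to $J^1X$. This section vanishes at $\nabla x$ for every $x\in X(\Gamma)$.

The Wronskian $q_2\,(dt)^3$ is a nonzero global form, with $6(g-1)$ zeros counted with multiplicity. The discriminant $\Delta=(q_1^2-4q_0q_2)(dt)^4$ is also a global form.

Discard the zeros of $\Delta$ if $\Delta\ne0$, and those of the Wronskian otherwise. This removes at most $8(g-1)$ points. Over the remaining points, $\{Q=0\}$ contains no fibre and its horizontal components are unramified. By Lemma 5.2, it suffices to find a nonzero $\chi_C$ on each horizontal component $C$, with total degree at most $34(g-1)$.

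If $\chi_C=0$ for all $\chi\in N_2$, Lemma 5.3 supplies a nonzero $\chi_C$ of degree at most $10d(g-1)$, where $d=\deg(C/X)$.

On each other component, choose $\chi\in N_2$ with $\chi_C\ne0$. At a pole $y$ of $\chi_C$ we have $\mu\ge2\ge e$. By (5.4), $t'$ has pole order $P_y=\mu-e\ge0$ there. By (5.5), the pole of $\chi_C$ has order at most
$$2P_y+e\le3P_y+2(e-1).$$
By Gauss's lemma, the pole orders of $t'$ above a point $x$, summed over all components, total at most $\operatorname{ord}_xq_2$. So $\sum P_y\le6(g-1)$. Also $\sum(e-1)\le8(g-1)$, since ramification occurs only over zeros of $\Delta$.

There are two possibilities.

* There is one component, of degree $2$. Then $\deg\chi_C\le\max(20,\,18+16)(g-1)=34(g-1)$.
* There are at most two components, each of degree $1$. Then $e=1$ everywhere, and the total degree is at most $(18+10)(g-1)$.

Adding the discarded points gives $\#X(\Gamma)\le42(g-1)$. $\square$
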